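# The Hodge-$\mathcal D$-conjecture for all K3 surfaces, and Beilinson's regulator for quartic surfaces over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the real regulator on $K_1$ is surjective for every projective K3 surface, every abelian surface and every smooth cubic fourfold. We then prove the corresponding arithmetic statement, with cycles defined over the ground field, for every smooth quartic surface over $\mathbb Q$ of geometric Picard number one, and for most quartics over any number field. For this we construct higher Chow cycles on the universal quartic whose regulators are regularized theta lifts.

## 1. Introduction

All Chow groups and higher Chow groups have rational coefficients. For a smooth complex projective variety $X$, Beilinson's real regulator
$$\operatorname{reg}:CH^p(X,1)\longrightarrow H^{2p-1}_{\mathcal D}(X,\mathbb R(p))\cong H^{p-1,p-1}(X,\mathbb R)$$
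is the case $m=1$ of the logarithmic formula in Lewis's paper [Le]. It sends $\sum (Z_j,f_j)$, where $\sum\operatorname{div}f_j=0$, to the current $\omega\mapsto\sum\int_{Z_j}\log|f_j|\,\omega$. The **Hodge-$\mathcal D$-conjecture** for $K_1$ asserts that the image spans the target.

There is a stronger arithmetic form. Let $X$ be a smooth projective surface over a number field $F$, with complex fibres $X_\sigma$ for $\sigma:F\to\mathbb C$. Let $\iota:H^2(X_\sigma)\to H^2(X_{\bar\sigma})$ be minus the map induced by complex conjugation of points. Then
$$H^3_{\mathcal D}(X_{/\mathbb R},\mathbb R(2))\cong\Big\{(\omega_\sigma)\in\bigoplus_\sigma H^{1,1}(X_\sigma,\mathbb R):\ \iota\omega_\sigma=\omega_{\bar\sigma}\Big\}.$$
Beilinson's conjecture on $L(H^2(X),s)$ at $s=1$ [Be] implies that regulators of cycles defined over $F$ span this space.

### Previous results

The Hodge-$\mathcal D$-conjecture fails for very general surfaces of degree at least 5 in $\mathbb P^3$ (Müller-Stach [MS], using Nori's theorem). It is still expected over $\overline{\mathbb Q}$.

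The best positive result I know is that of Chen and Lewis [CL]. They prove it for K3 and abelian surfaces outside an unspecified proper real-analytic subset of moduli, which does not decide it for a given surface. Collino [Co] constructed indecomposable cycles on general cubic fourfolds.

Over number fields, results concern special surfaces. Examples are products of modular curves [Be], certain elliptic surfaces [As], and squares of genus two curves with suitable torsion points [ABH].

### New results

**Theorem A.** *Let $X$ be a projective K3 surface, an abelian surface or a smooth cubic fourfold over an algebraically closed field $k\subset\mathbb C$. Then for every $p\geq 1$ the map*
$$CH^p(X,1)\otimes\mathbb R\to H^{p-1,p-1}(X_{\mathbb C},\mathbb R)$$
*is surjective.*

In particular, the indecomposable part of $CH^2(X,1)$ has rank at least $h^{1,1}-\rho(X)$ for every such surface, including those over $\overline{\mathbb Q}$.

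Call two complex K3 surfaces *isogenous* if their groups $H^2(\cdot,\mathbb Q)$ are Hodge isometric.

**Theorem B.** *Let $X\subset\mathbb P^3_F$ be a smooth quartic surface of geometric Picard number one over a number field $F$. Assume that the surfaces $X_\sigma$ are pairwise non-isogenous; this is vacuous for $F=\mathbb Q$. Then the Beilinson regulator*
$$CH^2(X,1)\otimes\mathbb R\to H^3_{\mathcal D}(X_{/\mathbb R},\mathbb R(2))$$
*is surjective.*

For $F=\mathbb Q$, the Lefschetz fixed point formula then gives at least $10-\frac12\chi(X(\mathbb R))$ independent indecomposable classes defined over $\mathbb Q$. The theorem applies to van Luijk's explicit quartics [vL]. Over any $F$ it applies to all quartics outside a thin set (Remark 6.1). No automorphy of $X$ is used. I do **not** prove that the classes can be chosen integral, nor the predicted formula for the $L$-value.

The cycles come from the following result, stated precisely in §4.

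**Theorem C.** *To every weakly holomorphic modular form $f$ of weight $-8$ for $SL_2(\mathbb Z)$ with rational coefficients one can attach a higher Chow cycle on the generic quartic surface over $\mathbb Q$ whose primitive regulator is the regularized theta lift of $f/\eta^3$.*

Sreekantan [Sr, §5.3] asked for such a relation. For analogues over modular curves see [DK] and [Du].

The idea for Theorem A is that isogenies transport regulators and isogeny classes are dense, so one nontrivial family of cycles suffices. Isogenies change the field of definition, so Theorem B needs a different argument. We show that failure of surjectivity would make a certain nonholomorphic series modular. Averaging over cusps then forces the series to vanish, which is incompatible with a transcendence property of periods.

## 2. Preliminaries

**Period domains.** Let $V$ be a rational quadratic space of signature $(b,2)$, with $Q(\lambda)=\frac12(\lambda,\lambda)$. It will be the primitive middle cohomology, with the sign of the intersection form reversed in the K3 case.

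A point $x$ of the period domain $D$ is a line $F^1=\mathbb Ce\subset V_{\mathbb C}$ with $(e,e)=0$ and $(e,\bar e)=-1$. It defines a Hodge structure of weight 0 with $F^0=e^\perp$. Its real $(0,0)$-part $V_+=V_+(x)$ is positive definite. The group $O(V_{\mathbb R})$ acts transitively on $D$. Projection to $V_+\otimes\mathbb C$ is
$$y_+=y+(y,\bar e)e+(y,e)\bar e .$$
For $\lambda\in V_{\mathbb R}$ put
$$z(\lambda)=(\lambda,e),\quad r(\lambda)=|z(\lambda)|^2,\quad s(\lambda)=Q(\lambda_+),\quad \|\lambda\|^2=s(\lambda)+r(\lambda).$$
Then $Q=s-r$. We write $D_\lambda\subset D$ for the hyperplane $z(\lambda)=0$.

**Normal functions.** The regulator commutes with algebraic correspondences, varies continuously in families, and satisfies $\operatorname{reg}(Z,a)=\log|a|\,[Z]$ for constant $a$. Write $\nu(\xi)$ for the primitive part of $\operatorname{reg}\xi$.

Let $\mathcal X\to S$ be a smooth family of hypersurfaces of dimension $2p-2$ over a smooth variety, with primitive variation $\mathbb V$ twisted to weight 0. A class $\xi\in CH^p(\mathcal X,1)$ defines an admissible extension of $\mathbb Q(0)$ by $\mathbb V(1)$; see [Sa], [KL]. We use two standard properties of such extensions.

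**(N1)** Locally the extension is given by a holomorphic section $y$ of $\mathbb V\otimes\mathcal O$, defined modulo $F^1+2\pi i\mathbb V_{\mathbb Q}$, whose derivatives lie in $F^0$. One has $\nu=(\operatorname{Re}y)_+$.

**(N2)** Suppose $\mathbb V$ extends across a smooth boundary divisor $\{t=0\}$. Then, modulo $F^1$, $y=\rho\log t+(\text{holomorphic})$ for a rational flat section $\rho$, the *residue*. If the family extends smoothly, $\rho$ is the primitive class of the boundary $\operatorname{res}\xi$ in the localization sequence.

**Lemma 2.1.** *Let $\mathcal X\to U$ be the universal smooth quartic surface ($p=2$) or cubic fourfold ($p=3$) over $\mathbb Q$, where $U$ is open in the projective space of equations. Every codimension $p$ cycle class supported over a divisor $N\subset U$ equals $\operatorname{res}\xi$ for some $\xi\in CH^p(\mathcal X_{U\setminus N},1)$.*

*Proof.* The variety $\mathcal X$ is open in a projective bundle over $\mathbb P^{2p-1}$. Its Chow ring is therefore generated by the hyperplane class $h$ and the hyperplane class of $U$. The latter vanishes, since $U$ is the complement of a hypersurface. So $CH^p(\mathcal X)=\mathbb Qh^p$, which injects into the Chow group of the generic fibre. The given cycle is thus zero in $CH^p(\mathcal X)$, and localization gives $\xi$. ∎

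## 3. Proof of Theorem A

**Lemma 3.1.** *Let $W\subset D$ be open and nonempty, and let $\nu$ be a continuous nowhere vanishing section of $V_+$ over $W$. For every $x\in D$, the vectors $g^{-1}\nu(gx)$, with $g\in O(V)$ rational and $gx\in W$, span $V_+(x)$.*

*Proof.* Let $I$ be their real span. The group $O(V_{\mathbb R})$ is generated by reflections, so its rational points are dense. As $I$ is closed, it contains $g^{-1}\nu(gx)$ for every real $g$ with $gx\in W$. Fix one such $g_0$, and take $g=g_0g_1$ with $g_1\in O(V_+(x))$. Then $I$ contains the $O(V_+(x))$-orbit of the nonzero vector $g_0^{-1}\nu(g_0x)$. ∎

For K3 surfaces, the existence of a suitable $\nu$ follows from [CL]. Since we need only one cycle, we give a short proof. It uses their degeneration idea and the chains of rational curves of Bryan and Leung [BL].

**Lemma 3.2.** *Let $h$ be a primitive vector of square $2d>0$ in the K3 lattice, and $V=h^\perp\otimes\mathbb Q$. There are $W$ and $\nu$ as in Lemma 3.1 such that each $\nu(w)$ is the primitive regulator of a cycle on a projective K3 surface with period $w$.*

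*Proof.* Take an elliptic K3 surface $X_0$ with a section $C$, an irreducible nodal fibre $N$, and a fibre $A+B$ of type $I_2$ with $C\cdot A=1$. For example, take $y^2=x(x^2+a_4x+a_8)$ with general binary forms $a_4,a_8$ of degrees 4 and 8. The class $C+(d+1)N$ is primitive of square $2d$, so we may choose a marking that identifies it with $h$. Write $A\cap B=\{P,P'\}$.

Form a tree $T_0$ of rational curves from $C$, $A$, $B$ and $d$ copies $N_1,\dots,N_d$ of the normalization of $N$. Glue $C$ to $A$ and to $N_1$. Glue $A$ to $B$ at $P$ only. Glue $N_i$ to $N_{i+1}$ at points lying on opposite branches of the node of $N$.

The map $\phi_0:T_0\to X_0$ is unramified and has class $h$. Its normal bundle is $\omega_{T_0}$, which has $h^0=0$ and $h^1=1$. By deformation theory (see [BHT]), the deformation space of $(X_0,\phi_0)$ is cut out in the 20-dimensional Kuranishi space of $X_0$ by at most one equation. It lies in the smooth hypersurface $S$ where $h$ remains algebraic, so it equals $S$. We obtain maps $\phi_w:T_w\to X_w$ for $w\in S$.

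The period map identifies $S$ with an open subset of $D$. Each $X_w$ is projective, since $h^2>0$. For very general $w$ we have $\operatorname{Pic}X_w=\mathbb Zh$, so $T_w$ is irreducible. Hence $T_w\cong\mathbb P^1$ off a proper analytic subset.

The two branches through $P'$ are transverse, so they give sections $P_A(w)$ and $P_B(w)$ with the same image in $X_w$. Add two sections through general points of $A$ and $B$, and stabilize the four-pointed curves. This maps our family to
$$\{ab=t(w)\}\subset\mathbb P^1\times\mathbb P^1\times S,\qquad t(0)=0,$$
where $a$ and $b$ are coordinates on $A$ and $B$ with poles at $P_A$ and $P_B$. On smooth $T_w$ we have $\operatorname{div}a=P_B-P_A$. So $\xi_w=\phi_{w*}(T_w,a)$ lies in $CH^2(X_w,1)$.

For $0<|t|<1$ we can write
$$\log|a|=\log^+|a|-\log^+|b|+\psi\log|t|,\qquad 0\le\psi\le1 .$$
As $w\to0$, the function $\psi$ tends to 1 on $B$ and to 0 on the other components, locally uniformly away from the nodes. Integrate against a smooth family of closed $(1,1)$-forms. The first two terms give bounded integrals, and small neighbourhoods of the nodes have uniformly small area. Therefore
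$$\operatorname{reg}(\xi_w)/\log|t(w)|\longrightarrow[B].$$
Since $B^2<0$, the class $[B]$ is not proportional to $h$. So $\nu(\xi_w)\neq0$ on a nonempty open set. ∎

*Proof of Theorem A.* Outside the middle degree, the target is spanned by algebraic classes, which are regulators of cycles $(Z,a)$. The same holds for the non-primitive line in the middle degree. First take $k=\mathbb C$.

*K3 surfaces.* Choose a primitive polarization and a marking of $X$, with period $x$. Take $W$ and $\nu$ from Lemma 3.2. If $g\in O(V)$ is rational and $gx\in W$, then $g^{-1}$, extended by $h\mapsto h$, is a Hodge isometry $H^2(X_{gx},\mathbb Q)\to H^2(X,\mathbb Q)$. Every rational Hodge isometry between projective K3 surfaces is algebraic, by Buskin [Bu] and Huybrechts [H2]. So $g^{-1}\nu(gx)$ is a primitive regulator on $X$. Lemma 3.1 finishes this case.

*Abelian surfaces.* The Kummer correspondence maps $H^2(\operatorname{Km}X,\mathbb Q)$ onto $H^2(X,\mathbb Q)$, so this case follows from the previous one.

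*Cubic fourfolds.* Cubics containing a plane form a divisor in $U$, whose general member contains a unique plane $\Pi$ (see [Vo]). Apply Lemma 2.1 to the cycle $\Pi-h^2/3$ over this divisor. By (N2), the resulting $\nu(\xi)$ is not identically zero. The period map is a submersion, so a local section of it gives $W$ and $\nu$ as in Lemma 3.1.

It remains to see that rational Hodge isometries between the primitive cohomologies of smooth cubic fourfolds are algebraic. By Beauville and Donagi [BD], the incidence correspondence identifies primitive $H^4$ with primitive $H^2$ of the variety of lines, reversing the sign of the form. Its inverse is algebraic: up to a scalar, it is cup product with the square of the Plücker class, followed by the transpose correspondence. Varieties of lines are projective of $K3^{[2]}$-type, and Markman [Ma] proved that rational Hodge isometries of $H^2$ between such varieties are algebraic. Lemma 3.1 now applies as before.

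*General $k$.* Choose finitely many cycles on $X_{\mathbb C}$ whose regulators span. Spread them out over a smooth $k$-variety $S$. Spanning is an open condition on $S(\mathbb C)$, and $S(k)$ is dense in the classical topology. Specializing at a suitable $k$-point gives the result. ∎

## 4. Cycles on the universal quartic and theta lifts

### 4.1. Statement

Let $\Lambda$ be the K3 lattice and $h\in\Lambda$ a vector with $h^2=4$. Let $\Gamma\subset O(\Lambda)$ be its stabilizer, and $V_{\mathbb Z}=h^\perp$ with the sign of the form reversed. Put
$$M=\{\beta-h/4:\ \beta\in\Lambda,\ \beta\cdot h=1\},\qquad M_n=\{\lambda\in M: Q(\lambda)=n+\tfrac18\}.$$
The set $M_n$ corresponds to $\beta^2=-2n$. The coset $M$ generates $V_{\mathbb Z}^\vee/V_{\mathbb Z}\cong\mathbb Z/4$. It is $\Gamma$-stable and disjoint from $-M$.

By the Torelli theorem, surjectivity of the period map and Saint-Donat's criterion (see [H1]), the periods of smooth quartics fill the complement in $D$ of the hyperplanes orthogonal to classes $\beta$ with
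$$(\beta^2,\beta\cdot h)=(-2,0),\ (0,2)\ \text{or}\ (0,1).$$
We call these hyperplanes *nodal*, *hyperelliptic* and *unigonal*. The unigonal ones are the $D_\mu$ with $\mu\in M_0$.

For $n\geq1$, let $N_n\subset U$ be the divisor of quartics having an algebraic class in $M_n$. It is defined over $\mathbb Q$. At a geometric generic point of $N_n$ the Picard number is two, so this class is unique, and hence Galois invariant. Represent it by a $\mathbb Q$-divisor and take closures in $\mathcal X$. Lemma 2.1 gives a class
$$\xi_n\in CH^2(\mathcal X_{U\setminus N_n},1),$$
defined over $\mathbb Q$, with this boundary.

Write $\tau=u+iv$ and $q^m=e^{2\pi im\tau}$. For a homogeneous polynomial $P$ of odd degree $j$ on $V_+$, possibly vector-valued, put
$$\Theta_P(\tau,x)=v\sum_{\lambda\in M}\big(e^{-\Delta/8\pi v}P\big)(\lambda_+)\,e^{-4\pi vr(\lambda)}q^{Q(\lambda)},$$
where $\Delta$ is the Laplacian of $V_+$. By [Bo, Theorem 4.1], this series has weight $17/2+j$ for the odd part of the Weil representation on $\mathbb C[\mathbb Z/4]$. That part is a character of $Mp_2(\mathbb Z)$. Such a character is determined by its value on $\tau\mapsto\tau+1$, here $e^{2\pi i/8}$. It is therefore the character of $\eta^3$, where $\eta$ is Dedekind's function. So $\Theta_P/\eta^3$ transforms with weight $7+j$ under $SL_2(\mathbb Z)$. Write $\Theta$ for the case $P(\lambda_+)=\lambda_+$.

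Let $f$ be weakly holomorphic of weight $-8$ with rational coefficients. Write
$$f/\eta^3=\sum_{n\in\mathbb Z}c_f(n)q^{-n-1/8},\qquad c_f(\lambda)=c_f(n)\ \text{ for }\lambda\in M_n .$$
Let $\mathcal F_T$ be the standard fundamental domain cut off at $v=T$. Define
$$\xi_f=\sum_{n\ge1}c_f(n)\xi_n,\qquad \Phi_f(x)=\lim_{T\to\infty}\int_{\mathcal F_T}f\eta^{-3}\,\Theta(\tau,x)\,\frac{du\,dv}{v^2}.$$
The first sum is finite.

**Theorem C (precise form).** *On every smooth quartic outside the divisors $N_n$ with $c_f(n)\ne0$, we have $\nu(\xi_f)=-\frac12\Phi_f$.*

### 4.2. A differential equation

Take a holomorphic disc $\zeta\mapsto x(\zeta)$ in $D$, and put $\partial=\partial/\partial\zeta$ and $t=(\partial e)_+$. As the disc through a given point varies, $t$ takes every value in $V_+\otimes\mathbb C$. For a section $b$ of $V_+\otimes\mathbb C$, set $\nabla b=(\partial b)_+$ and $\bar\nabla b=(\bar\partial b)_+$. Define the real operator
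$$\square b=\nabla\bar\nabla b+\bar\nabla\nabla b-(b,t)\bar t-(b,\bar t)t .$$

**Lemma 4.1.**

1. *If $y$ is holomorphic and $(\partial y,e)=0$, then $\square y_+=0$. In particular $\square\nu(\xi)=0$.*
2. *If $b$ is real and $\square b=0$, then $\partial\bar\partial|b|^2=2|\nabla b|^2+2|(b,t)|^2$.*
3. *Put $P(\lambda)=|(\lambda,t)|^2\lambda_+$. For constant real $\lambda$ and a smooth function $g$ of $r=r(\lambda)$,*
$$\square(g\lambda_+)=2(rg')'P(\lambda)+rg'\,\Delta P(\lambda),$$
*where $\Delta P(\lambda)=2|t|^2\lambda_++2(\lambda,t)\bar t+2(\lambda,\bar t)t$.*

*Proof.* For any section $y$ of $V_{\mathbb C}$,
$$\nabla y_+=(\partial y)_++(y,\bar e)t,\qquad \bar\nabla y_+=(\bar\partial y)_++(y,e)\bar t .$$
At a given point we may choose the phase of $e$ so that $\partial e=t$ and $\bar\partial e=0$. Then $\bar\partial t=|t|^2e$ there.

Under the hypotheses of (1), these formulas give $\nabla\bar\nabla y_+=(y,t)\bar t$ and $\bar\nabla\nabla y_+=(y,\bar t)t$. With (N1), this proves (1). Part (2) is the Leibniz rule. Part (3) follows from the Leibniz rule, the equation $\square\lambda_+=0$, and
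$$\nabla\lambda_+=\overline{z(\lambda)}\,t,\qquad \partial r=\overline{z(\lambda)}\,(\lambda,t),\qquad \partial\bar\partial r=|(\lambda,t)|^2+r|t|^2 .\qquad∎$$

Let $L=-2iv^2\,\partial/\partial\bar\tau$ be the lowering operator, so that $L(\varphi(v)q^m)=v^2\varphi'(v)q^m$. For smooth $g$ of weight 2, Stokes' theorem gives
$$\int_{\mathcal F_T}Lg\,\frac{du\,dv}{v^2}=\int_0^1g(u+iT)\,du.\tag{4.1}$$
Put $E(y)=\int_1^\infty e^{-yt}\,dt/t$. Then $E(y)+\log y$ is entire, and $E(y)\le e^{-y}\log(1+1/y)$ for $y>0$.

**Lemma 4.2.** *The lift $\Phi_f$ is a real $\Gamma$-equivariant section of $V_+$. Near any $x_0\in D$,*
$$-\tfrac12\Phi_f=\sum_{\lambda\in M,\ x_0\in D_\lambda}c_f(\lambda)\lambda_+\log|z(\lambda)|+(\text{smooth}).$$
*Away from these singularities, $\square\Phi_f=0$ on every disc.*

*Proof.* Equivariance is clear, and reality follows from the symmetry $u\mapsto-u$. The region $v\le1$ contributes a smooth section. The region $v\geq1$ contributes
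$$\sum_{\lambda\in M}c_f(\lambda)\lambda_+E(4\pi r(\lambda)).$$
We have $c_f(n)=0$ for $n\gg0$ and $c_f(n)=O(e^{C\sqrt{|n|}})$. So, apart from finitely many terms, this series converges locally uniformly with all its derivatives. This gives the singularities.

Lemma 4.1(3) with $g=e^{-4\pi vr}$ gives
$$\square\Theta=-8\pi v^2\sum_{\lambda\in M}\Big((1-4\pi vr)P+\frac r2\Delta P\Big)e^{-4\pi vr}q^{Q(\lambda)}=-8\pi L\Theta_P .$$
The function $f\eta^{-3}\Theta_P$ has weight 2. By (4.1),
$$\square\Phi_f=-8\pi\lim_{T\to\infty}\sum_{\lambda\in M} c_f(\lambda)\Big(TP-\frac{\Delta P}{8\pi}\Big)e^{-4\pi Tr(\lambda)}=0 .\qquad∎$$

### 4.3. Proof of Theorem C

Let $\mathcal H$ be the locally finite arrangement consisting of the nodal, hyperelliptic and unigonal hyperplanes, together with the $D_\lambda$ for which $c_f(\lambda)\neq0$.

**Descent to $D$.** After adding a level structure, the period map from $U$ is a principal $PGL_4$-bundle onto its image. Since $H^1(PGL_4(\mathbb C),\mathbb Q)=0$, an admissible normal function is constant on its fibres. So the normal function of $\xi_f$ descends. It remains admissible, because admissibility is tested on curves and curves lift after finite covers. Thus $\nu=\nu(\xi_f)$ is a $\Gamma$-equivariant section on $D\setminus\mathcal H$.

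By (N2), each $H\in\mathcal H$ has a residue $\rho_H\in V$, and $\rho_{\gamma H}=\gamma\rho_H$. On a small ball, let $z_H$ be an equation for $H$. The section $y-\sum\rho_H\log z_H$ of $(V\otimes\mathcal O)/F^1$ is single-valued and extends across the smooth points of $\mathcal H$. By Hartogs' theorem it extends over the ball. Hence
$$\nu=\sum_H(\rho_H)_+\log|z_H|+(\text{smooth}).$$

**The residues.** Suppose $H$ meets the locus of smooth quartics. By construction, $\rho_H=\sum c_f(\lambda)\lambda$, summed over the $\lambda\in M$ with $D_\lambda=H$.

For any $H=D_\lambda$, the stabilizer of $H$ contains a finite index subgroup of $O(V_{\mathbb Z}\cap\lambda^\perp)$. This subgroup fixes no nonzero vector of $\lambda^\perp$, so $\rho_H\in\mathbb Q\lambda$.

Suppose $H=D_\lambda$ is nodal, or hyperelliptic but not unigonal. Then some element of $\Gamma$ sends $\lambda$ to $-\lambda$. In the nodal case, take the reflection in $\beta$. In the hyperelliptic case, the lattice $\langle\beta,h-\beta\rangle$ is primitive: a proper even overlattice would contain $\beta/2$ or $(h-\beta)/2$, making $H$ unigonal. Isometries of primitive nondegenerate rank two sublattices extend to $\Lambda$ [Ni, Theorem 1.14.4], so we can exchange $\beta$ and $h-\beta$. In both cases $\rho_H=0$. Also $\mathbb Q\lambda\cap M=\emptyset$, so $\Phi_f$ has no singularity along $H$ either.

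Finally, $M_0$ is a single $\Gamma$-orbit, since in that case $\langle h,\beta\rangle$ is a unimodular hyperbolic plane. Distinct unigonal hyperplanes are disjoint. Indeed, if distinct $\mu,\mu'\in M_0$ lay in the same $V_+(x)$, then $\mu-\mu'\in V_{\mathbb Z}$ would have square in $(0,1]$, whereas $V_{\mathbb Z}$ is even.

Put $\delta=\nu+\frac12\Phi_f$. We have shown that $\delta$ is smooth off the unigonal hyperplanes. Moreover, there is one constant $\kappa$ such that, for each $\mu\in M_0$, the section
$$\delta_\mu=\delta-\kappa\,\mu_+\log r(\mu)$$
is smooth near $D_\mu$. By Lemmas 4.1 and 4.2 and continuity, $\square\delta=0$ wherever $\delta$ is smooth.

**The maximum principle.** Torsion-free arithmetic quotients of $D$ and $D_\mu$ have dimensions 19 and 18. Their Baily–Borel boundaries have dimension at most one. So any two points in a connected component lie on a connected complete curve.

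By Lemma 4.1(3) and continuity, $\square\delta_\mu=-\kappa\,\Delta P(\mu)$ near $D_\mu$. On a disc inside $D_\mu$ we have $\mu_+=\mu$ and $(\mu,t)=0$. Pairing with $\mu$ gives
$$\partial\bar\partial(\delta_\mu,\mu)=-\kappa(\mu,\mu)|t|^2 .$$
The function $(\delta_\mu,\mu)$ descends to an arithmetic quotient of $D_\mu$. Integrating over a complete curve gives $\kappa=0$.

So $\delta$ is smooth on $D$. By Lemma 4.1(2), $|\delta|^2$ is plurisubharmonic. It is therefore constant on complete curves, and hence locally constant. The same formula now gives $(\delta,t)=0$ for every $t$. Thus $\delta=0$. ∎

## 5. Periods of quartics over number fields

Let $X/F$ be as in Theorem B, and mark each $X_\sigma$. Let $\mathcal M=\bigsqcup_\sigma M^\sigma$ be the disjoint union of one copy of $M$ for each $\sigma$. On $M^\sigma$, the quantities $z,r,s,\|\cdot\|$ are computed at the period $x_\sigma$.

Each $z_\sigma:V\to\mathbb C$ is injective, because the Picard number is one. The isometry $\iota$ fixes $h$ and exchanges $H^{2,0}$ and $H^{0,2}$. It therefore maps $M^\sigma$ to $M^{\bar\sigma}$, and we may choose the vectors $e_\sigma$ so that $z(\iota\lambda)=\overline{z(\lambda)}$.

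Part (1) of the next lemma is due to Tretkoff [Tr]. The use of heights of isogenous points in part (2) is in the spirit of Charles [Ch].

**Lemma 5.1.**

1. *For each $\sigma$, some ratio $z_\sigma(\lambda)/z_\sigma(\mu)$ is transcendental.*
2. *There is $C$ such that $r(\lambda)\geq\exp(-(2+\|\lambda\|)^C)$ for all $\lambda\in\mathcal M$.*

*Proof.* Fix $x=x_\sigma$. The Kuga–Satake construction lets $\operatorname{GSpin}(V)$ act by symplectic similitudes on the even Clifford algebra $C^+(V)$. It embeds $D$ equivariantly in the union of the two Siegel half-spaces, by an algebraic map defined over $\mathbb Q$. A self-dual lattice gives principally polarized abelian varieties $A_{x'}$ for $x'\in D$, of dimension $g$, say. The variety $A_x$ is defined over $\overline{\mathbb Q}$ [De], [An].

(1) Otherwise the Siegel point of $A_x$ is algebraic. By the theorem of Cohen and Shiga–Wolfart [SW], $A_x$ then has complex multiplication. So the Mumford–Tate group of $V$ is a torus in $SO(V)$. As $\dim V=21$ is odd, this torus fixes a nonzero rational vector. That contradicts the Picard number being one.

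(2) We may assume $r(\lambda)$ is small. Then $Q(\lambda)\geq1/8$, since $Q(\lambda)\in\frac18+\mathbb Z$ and $Q(\lambda)\geq-r(\lambda)$. Reflection in $\lambda$ sends $e$ to $e-z(\lambda)\lambda/Q(\lambda)$. It therefore sends $x$ to a point $x'\neq x$ at distance $O(\sqrt{r(\lambda)})$.

On $D$, this reflection is induced by $\lambda\epsilon\in\operatorname{GSpin}(V)$, where $\epsilon$ is the product of a fixed orthogonal basis of $V$. The matrix of $\lambda\epsilon$ is linear in $\lambda$. After clearing a fixed denominator, it gives an isogeny $A_x\to A_{x'}$ of degree $d\le(2+\|\lambda\|)^{O(1)}$ that respects polarizations up to a scalar.

There are at most $d^{O(1)}$ subgroups of order $d$ in $A_x$. So the point defined by $x'$ in the moduli space $\mathcal A_{g,3}$ with level 3 structure is algebraic, of degree $O(d^{O(1)})$. Faltings' inequality $h_{\rm Fal}(A_{x'})\le h_{\rm Fal}(A_x)+\frac12\log d$ and his comparison of heights [Fa] bound its Weil height by $O(1+\log d)$.

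Choose rational functions on $\mathcal A_{g,3}$, defined over $\overline{\mathbb Q}$, that give local coordinates at the image of $x$. The map $D\to\mathcal A_{g,3}$ is injective near $x$, so one of these functions takes different values at $x$ and $x'$. The difference is a nonzero algebraic number $\alpha$ with $|\alpha|\ll\sqrt{r(\lambda)}$. Its degree and logarithmic height are bounded by a power of $2+\|\lambda\|$. Liouville's inequality $\log|\alpha|\geq-\deg(\alpha)\,h(\alpha)$ proves (2). ∎

This bound improves substantially at infinitely many scales.

**Lemma 5.2.** *There are arbitrarily large $N$ such that $r(\lambda)\geq\exp(-N^{1/4})$ for all $\lambda\in\mathcal M$ with $\|\lambda\|\le N^2$.*

*Proof.* Suppose not. Fix $K>8C$, take $N$ large, and put $N_j=N^{K^j}$ for $1\le j\le22[F:\mathbb Q]$. Choose $\lambda_j$ with $\|\lambda_j\|\le N_j^2$ and $r(\lambda_j)<\exp(-N_j^{1/4})$.

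Some 22 of these vectors lie in the same $M^\sigma$. By Cramer's rule they satisfy a nontrivial linear relation with integer coefficients of size $N^{O(1)}$. Let $j$ be the least index occurring in it. Applying $z_\sigma$ to the relation gives
$$r(\lambda_j)\le N^{O(1)}\exp(-N_j^{K/4}).$$
For large $N$ this contradicts Lemma 5.1(2). ∎

Call $\lambda'\in\mathcal M$ a *partner* of $\lambda$ if $Q(\lambda')=Q(\lambda)$ and $r(\lambda')=r(\lambda)$. Partners have the same norm $\|\cdot\|$.

**Lemma 5.3.** *For $\lambda\in M^\sigma$ outside a set of density zero, the only partners of $\lambda$ are $\lambda$ and $\iota\lambda$.*

*Proof.* Write $z=z_\sigma$. Choose a finitely generated normal $\mathbb Q$-algebra $R\subset\mathbb C$ that is stable under conjugation, contains every $z_{\sigma'}(V)$, and in which some nonzero value of $z$ is a unit. Let $Y=\operatorname{Spec}R$. Let $K=R\cap\overline{\mathbb Q}$, which is a number field.

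*Step 1: partners differ by units.* The hypersurface $\{z(\lambda)=0\}\subset Y\times\mathbb A(V)$ is isomorphic to $Y\times\mathbb A^{20}$, so it is integral. By Lemma 5.1(1) it dominates $\mathbb A(V)$. Over a dense open set, the projection factors as a map with geometrically integral fibres followed by a connected finite étale cover. By Hilbert irreducibility, the fibre $\operatorname{Spec}R/(z(\lambda))$ is integral for $\lambda$ outside a thin set. Thin sets have density zero [Se, Chapters 9 and 13]. So we may assume $z(\lambda)$ is a prime element of $R$.

A partner $\lambda'$ satisfies $z(\lambda')\overline{z(\lambda')}=z(\lambda)\overline{z(\lambda)}$. After replacing $\lambda'$ by $\iota\lambda'$ if necessary, we get
$$z_{\sigma'}(\lambda')=u\,z(\lambda),\qquad u\in R,\quad u\bar u=1.\tag{5.1}$$

*Step 2: only finitely many units matter.* A valuation trivial on $\mathbb Q$ takes finitely many values on a finite-dimensional $\mathbb Q$-vector space. So the divisor of $u$ on a normal compactification of $Y$ has only finitely many possibilities. Hence $u=\alpha u_0$, with $\alpha\in K^\times$ and $u_0$ in a fixed finite set.

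By Lemma 5.1(1), $z(V)$ spans a $K$-vector space of dimension at least two. Choose $K$-linear maps $\ell_1,\ell_2:R\to K$ such that the linear forms $z_i=\ell_i\circ z$ are not proportional and take algebraic integer values on $V_{\mathbb Z}^\vee$. After adding a suitable integer multiple of $z_1$ to $z_2$, the norm forms $p_i=N_{K/\mathbb Q}\circ z_i$ are coprime polynomials.

For a positive integer $T$, impose the conditions
$$\gcd(p_1(\lambda),p_2(\lambda))\le T,\qquad |j(z_1(\lambda))|\geq\|\lambda\|/T\ \text{ for all } j:K\to\mathbb C .\tag{5.2}$$
They fail on a set whose upper density tends to zero as $T\to\infty$. For large common prime factors this is Ekedahl's sieve [Po, Lemma 5.1]. High powers of a fixed prime are rare, because the $p$-adic zero set of $p_1$ has measure zero. The last condition removes small conical neighbourhoods of finitely many proper subspaces.

By (5.1), $\alpha z_i(\lambda)=\ell_i(z_{\sigma'}(\lambda')/u_0)$. The right side is linear in $\lambda'$. So it lies in a fixed fractional ideal $\mathfrak a$ of $K$, and its conjugates are $O(\|\lambda\|)$. In particular $\alpha p_i(\lambda)\in\mathfrak a$. Under (5.2), it follows that $T!\,\alpha\in\mathfrak a$ and that all conjugates of $\alpha$ are $O(T)$. Thus, for fixed $T$, only finitely many $u$ occur.

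*Step 3: a single unit.* Fix $u$ and $\sigma'$. Consider the vectors $\lambda$ having a partner that satisfies (5.1). If they lie in a hyperplane or a quadric, they have density zero. Otherwise $\psi=z_{\sigma'}^{-1}\circ(uz)$ is defined on all of $V$ and preserves $Q$. It is then a Hodge isometry from $(V,x_\sigma)$ to $(V,x_{\sigma'})$, so $\sigma'=\sigma$ by hypothesis.

An isometry of an odd-dimensional space has an eigenvalue $\pm1$. Since $z\circ\psi=uz$ and $z$ is injective, this gives $u=\pm1$ and $\psi=\pm1$. As $M\cap-M=\emptyset$, we conclude that $\lambda'=\lambda$.

Letting $T\to\infty$ proves the lemma. ∎

## 6. Proof of Theorem B

The classes $(h,a)$ with $a\in F^\times$ span the non-primitive part of Deligne cohomology. Suppose the regulator is not surjective. Then there is a nonzero tuple $\omega_\sigma\in V_+(x_\sigma)$, with $\iota\omega_\sigma=\omega_{\bar\sigma}$, that is orthogonal to all regulators.

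The surface $X$ lies on no $N_n$. So each $\xi_f$ restricts to a class in $CH^2(X,1)$, defined over $F$. Theorem C gives
$$\sum_\sigma(\Phi_f(x_\sigma),\omega_\sigma)=0\quad\text{for every } f.\tag{6.1}$$

For $\lambda\in M^\sigma$ put $a(\lambda)=(\lambda,\omega_\sigma)$. Then $a(\iota\lambda)=a(\lambda)$ and $|a(\lambda)|\ll\sqrt{s(\lambda)}$. For $\operatorname{Im}\tau=v>0$ and $\operatorname{Im}w=-y<0$, define
$$G(\tau,w)=\sum_{\lambda\in\mathcal M}a(\lambda)\,E\big(-2\pi i(\tau-w)r(\lambda)\big)\,q^{Q(\lambda)} .$$
The term indexed by $\lambda$ has absolute value at most
$$|a(\lambda)|\,e^{-2\pi(vs(\lambda)+yr(\lambda))}\log\Big(1+\frac1{2\pi(v+y)r(\lambda)}\Big).\tag{6.2}$$
By Lemma 5.1(2) the logarithm grows at most polynomially in $\|\lambda\|$. So $G$ converges absolutely and is holomorphic in both variables.

### Step 1: $G$ is modular

This step follows the comparison by Ehlen and Sankaran [ES] of Kudla's Green functions with theta lifts.

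Put $G_0(\tau)=G(\tau,\bar\tau)/\eta^3$ and $\theta=\sum_\sigma(\Theta(\tau,x_\sigma),\omega_\sigma)/\eta^3$. Then $G_0$ has period 1, $\theta$ has weight 8, and $LG_0=-\theta$.

Multiply $G_0$ by a smooth function of $v$ equal to 0 for $v\le2$ and to 1 for $v\geq3$. Extend the result from the cusp to a function $G_1$ of weight 10 for $SL_2(\mathbb Z)$. Then $LG_1+\theta$ vanishes near the cusp. By Serre duality, and since there are no cusp forms of weight $-8$, it equals $LG_2$ for a smooth $G_2$ of weight 10 that is holomorphic at the cusp. Add to $G_1-G_2$ a suitable multiple of the Eisenstein series $E_{10}$. We obtain a function $\widetilde G$ of weight 10 with
$$L\widetilde G=-\theta,\qquad \eta^3(\widetilde G-G_0)=\sum_{n\geq1}b_nq^{n+1/8}.$$

Apply (4.1) to $f\widetilde G$, and use (6.1):
$$0=\lim_{T\to\infty}\int_0^1(f\widetilde G)(u+iT)\,du=\sum_{n\geq1}c_f(n)b_n+\lim_{T\to\infty}\sum_{\lambda\in\mathcal M}c_f(\lambda)a(\lambda)E(4\pi Tr(\lambda)).$$
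The last limit is zero. For $f=E_4\,j^{m-1}/\eta^{24}$ we have $c_f(m)=1$ and $c_f(n)=0$ for $n>m$. By induction on $m$, all $b_m$ vanish. Thus $G_0=\widetilde G$.

A holomorphic function of $(\tau,w)$ is determined by its values on $w=\bar\tau$. So $G(\tau,w)/\eta(\tau)^3$ has weight $(10,0)$ for the diagonal action of $SL_2(\mathbb Z)$. In particular, if $\gamma$ has bottom row $(c,d)$, then
$$|G(\gamma\tau,\gamma w)|=|c\tau+d|^{23/2}\,|G(\tau,w)|.\tag{6.3}$$

### Step 2: $G$ is small near many cusps

Fix $t>0$; implied constants may depend on $t$. Let $N\to\infty$ through the values given by Lemma 5.2, and put $y=\exp(-N^{1/3})$. For a rational number $\alpha$ of denominator $c\le2N$, put
$$w_\alpha=\alpha-iy,\qquad\tau_\alpha=w_\alpha+it.$$
We claim that
$$G(\tau_\alpha,w_\alpha)\to0\quad\text{uniformly in }\alpha.\tag{6.4}$$

Choose $\gamma$ sending $\alpha$ to $\infty$. For large $N$,
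$$|c\tau_\alpha+d|\geq\frac t2,\qquad\operatorname{Im}\gamma\tau_\alpha\geq\frac1{4N^2t},\qquad-\operatorname{Im}\gamma w_\alpha\geq\frac1{4N^2y}.$$
By (6.2), (6.3) and Lemma 5.1(2),
$$|G(\tau_\alpha,w_\alpha)|\ll\sum_{\lambda\in\mathcal M}(2+\|\lambda\|)^{C+1}\exp\Big(-\frac{\pi s(\lambda)}{2N^2t}-\frac{\pi r(\lambda)}{2N^2y}\Big).$$
If $\|\lambda\|\le N^2$, Lemma 5.2 gives $r(\lambda)/(N^2y)\geq N$ for large $N$. These terms contribute at most $N^{O(1)}e^{-N}$. If $\|\lambda\|>N^2$, the exponential is at most $e^{-\varepsilon\|\lambda\|^2/N^2}\le e^{-\varepsilon\|\lambda\|}$ for a fixed $\varepsilon>0$. These terms are bounded by the tail of a convergent series. This proves (6.4).

### Step 3: averaging over cusps

For $n\in\mathbb Z$ put
$$A_n=e^{-2\pi t(n+1/8)}\sum_{\lambda\in\mathcal M,\ Q(\lambda)=n+1/8}a(\lambda)E(2\pi tr(\lambda)).$$
These numbers do not depend on $N$, and
$$G(\tau_\alpha,w_\alpha)=\sum_nA_n\,e^{2\pi(n+1/8)y}\,e^{2\pi i(n+1/8)\alpha}.$$
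We need the estimate
$$\sum_n|A_n|\,e^{2\pi(n+1/8)y}\log(2+|n|)\ll\log^2(1/y)=N^{2/3}.\tag{6.5}$$
For $y<t/2$, the bound (6.2) shows that the left side is
$$\ll\sum_{\lambda\in\mathcal M}\sqrt s\;e^{-\pi ts}\,e^{-2\pi yr}\log\Big(1+\frac1{2\pi tr}\Big)\log(2+s+r).$$
The terms with $r\le1$ contribute $O(1)$, by Lemma 5.1(2). For $S,R\geq1$, comparison with volume shows that there are $O(S^{19/2}R)$ vectors with $s\le S$ and $r\le R$. The exponent of $R$ is 1 because the negative part of $V_{\mathbb R}$ is a plane. Since $\log(1+1/2\pi tr)\ll1/r$, the range $2^j<r\le2^{j+1}$ contributes $O\big((j+1)e^{-2\pi2^jy}\big)$. Summing over $j\geq0$ gives (6.5).

Fix $m\in\mathbb Z$. For a prime $p\in[N,2N]$, average $e^{-2\pi i(m+1/8)\alpha}G(\tau_\alpha,w_\alpha)$ over $\alpha=0,\frac1p,\dots,\frac{p-1}p$. By (6.4),
$$\sum_{n\equiv m\ (\mathrm{mod}\ p)}A_n\,e^{2\pi(n+1/8)y}=o(1),$$
uniformly in $p$.

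Now average over these primes, of which there are $\gg N/\log N$. A nonzero integer $n-m$ is divisible by at most $\log|n-m|/\log N$ of them. By (6.5), the terms with $n\neq m$ contribute $O(N^{-1}\cdot N^{2/3})=o(1)$ to the average. The term $n=m$ tends to $A_m$. Hence $A_m=0$.

### Step 4: conclusion

We have shown that $A_m=0$ for all $m$ and all $t>0$. Removing the exponential prefactor and differentiating in $t$ gives
$$\sum_{Q(\lambda)=m+1/8}a(\lambda)\,e^{-2\pi tr(\lambda)}=0 .$$
For fixed $m$, only finitely many $\lambda$ have $r(\lambda)$ below a given bound. By uniqueness of Dirichlet series, the sum of $a(\lambda')$ over the partners $\lambda'$ of any given $\lambda$ is zero.

By Lemma 5.3, for a density one set of $\lambda\in M^\sigma$ this sum is $a(\lambda)$ or $2a(\lambda)$. So the linear form $(\cdot,\omega_\sigma)$ vanishes on a density one subset of $M^\sigma$. Hence $\omega_\sigma=0$ for every $\sigma$. This contradiction proves Theorem B. ∎

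**Remark 6.1.** The hypotheses of Theorem B hold outside a thin subset of $(\operatorname{Res}_{F/\mathbb Q}U)(\mathbb Q)$. Indeed, on this variety the Zariski closure of the geometric monodromy of $\bigoplus_\sigma V\otimes\mathbb Q_\ell$ contains $\prod_\sigma SO(V)$. By Hilbert irreducibility for $\ell$-adic representations [Se, §10.6], the Galois image contains the geometric monodromy outside a thin set. An extra divisor class, or an isogeny between distinct conjugates (which is algebraic by [Bu]), would be fixed by an open subgroup of the Galois group. That is impossible.
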